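\documentclass{amsart}

\usepackage{amssymb}
\renewcommand{\d}{\partial}
\renewcommand{\phi}{\varphi}
\newcommand{\ddc}{dd^c}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Asymptotics of the $J$-flow without stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine the limit of the trace along the $J$-flow on any compact
  K\"ahler manifold, with no stability assumption. The trace converges at
  every point, and its distribution converges to a measure given by
  intersection numbers on modifications. We deduce the conjecture of
  Lejmi-Sz\'ekelyhidi on the infimum of the energy. On toric manifolds the
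  trace converges uniformly on the moment polytope to a convex function,
  whose sublevel sets solve a problem of Cheeger type. We also treat general
  inverse $\sigma_k$ flows.
\end{abstract}

\maketitle

\section{Introduction}
Fix a compact connected K\"ahler manifold $(M,\alpha)$ of dimension $n$ and a
second K\"ahler class $\Omega$, and write
$\ddc=\frac{\sqrt{-1}}{2\pi}\d\overline{\d}$. Starting from a metric
$\omega_0\in\Omega$, the $J$-flow of Donaldson~\cite{Don99} and
X.~X.~Chen~\cite{Chen04} produces metrics $\omega_t=\omega_0+\ddc\phi_t$ by
solving
\begin{equation}\label{eq:Jflow}
  \frac{\d\phi_t}{\d t}=-\Lambda_{\omega_t}\alpha,\qquad \phi_0=0.
\end{equation}
A subvariety $Z\subset M$ of dimension $q\geq1$ has a slope
\[ c(Z)=\frac{q\int_Z\alpha\wedge\omega_0^{q-1}}{\int_Z\omega_0^q}, \]
and we put $c=c(M)$. By Song-Weinkove~\cite{SW08}, the metrics $\omega_t$
converge smoothly exactly when $\Lambda_\omega\alpha=c$ has a solution in
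$\Omega$. Collins-Sz\'ekelyhidi~\cite{CS17} proved that this depends only on
the classes $\Omega$ and $[\alpha]$, and that for toric $M$ it happens if and
only if $c(Z)<c$ for all proper toric subvarieties. The corresponding criterion
for general $M$, conjectured in \cite{LSz15}, is now a theorem through the work
of G.~Chen~\cite{GChen21}, Datar-Pingali~\cite{DP21} and Song~\cite{Song20}.

This paper is about what the flow does when the criterion fails. Examples with
Calabi symmetry were worked out by Fang-Lai~\cite{FL13}, and Yao~\cite{Yao14}
studied the toric case on the moment polytope. Datar-Mete-Song~\cite{DMS}
proposed a general picture modelled on the Harder-Narasimhan filtration. Call
$\gamma$ a \emph{residual class} if it is a nef class of the form
$\pi^*\Omega-[D]$, where $\pi:Y\to M$ is a modification by a compact K\"ahler
manifold and $D$ is an effective $\R$-divisor. They defined the minimal slope
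\begin{equation}\label{eq:zeta}
  \zeta=\inf\left\{\frac{n\,\pi^*[\alpha]\cdot\gamma^{n-1}}{\gamma^n}\,:\,
  \gamma\text{ residual},\ \gamma^n>0\right\},
\end{equation}
and predicted that the flow converges to a current solving
$\Lambda_\omega\alpha=\zeta$, while the remaining volume bubbles off. The
semistable case, where $c(Z)\leq c$ for all $Z$, was studied by
Murakami~\cite{Mur26} and Fang-Ma~\cite{FM26}, and Fu~\cite{Fu26} showed that
it is characterized by $\zeta=c$. The strongest result we know in general is
due to Liu~\cite{Liu26}. He proved that $\omega_t$ always converges to a
current as predicted, smoothly outside a proper analytic set. He also showed
that $\Lambda_{\omega_t}\alpha\to\zeta$ in $L^p$ of a fixed volume form, and
uniformly in the semistable case.

When $\zeta<c$, a definite part of the volume $\omega_t^n$ concentrates on the
analytic set, and the limit current does not record the behavior of the flow
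there. In particular it does not give the limit of the energy
$\int_M(\Lambda_{\omega_t}\alpha)^2\omega_t^n$. Our main result accounts for
all of the volume. To state it, define a convex function of $s\in\R$ by
\begin{equation}\label{eq:V}
  \V(s)=\max\Big\{0,\ \sup_{\gamma\text{ residual}}
  \big(s\,\gamma^n-n\,\pi^*[\alpha]\cdot\gamma^{n-1}\big)\Big\},
\end{equation}
and let $\nu=\V''$ in the sense of distributions. This is a positive measure on
$\R$ which depends only on $\Omega$ and $[\alpha]$.

\begin{thm}\label{thm:main}
  Let $\omega_t$ be any solution of the $J$-flow on $M$.
  \begin{enumerate}
  \item The push-forward of $\omega_t^n$ by the function
    $\Lambda_{\omega_t}\alpha$ converges weakly to $\nu$. For every convex
    $\Phi:(0,\infty)\to\R$,
    \[ \lim_{t\to\infty}\int_M\Phi(\Lambda_{\omega_t}\alpha)\,\omega_t^n
      =\inf_{\omega\in\Omega}\int_M\Phi(\Lambda_\omega\alpha)\,\omega^n
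      =\int\Phi\,d\nu. \]
  \item The support of $\nu$ is an interval $[\zeta,\xi]$, with $\zeta$ as in
    \eqref{eq:zeta}, and
    \[ \min_M\Lambda_{\omega_t}\alpha\to\zeta,\qquad
       \max_M\Lambda_{\omega_t}\alpha\to\xi. \]
    Moreover $\xi=\sup_Zc(Z)$, over all subvarieties including $M$.
  \item The measure $\nu$ has an atom at $\zeta$, and
    $s\mapsto\nu([\zeta,s])^{1/n}$ is concave on $[\zeta,\infty)$. In
    particular $\nu$ is absolutely continuous away from $\zeta$.
  \end{enumerate}
\end{thm}

One can think of $\nu$ as the Harder-Narasimhan type of the pair
$(\Omega,[\alpha])$. It has barycenter $c$, so it is a point mass exactly in
the semistable case, where we recover the characterization of Fu and the
uniform convergence of Liu. In every other case the slopes fill a whole
interval, in contrast with vector bundles. On surfaces $\V$ has the closed form
\begin{equation}\label{eq:surface}
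  \V(s)=\frac1s\Big(\vol(s\Omega-[\alpha])-[\alpha]^2\Big)_+,\qquad s>0,
\end{equation}
where $x_+=\max\{x,0\}$.

The next result describes the flow at all points of $M$, including those where
the metrics blow up. Its last assertion is an analog, for unstable classes, of
the independence of $\alpha$ proved in \cite{CS17}.

\begin{thm}\label{thm:ray}
  There is a geodesic ray $\ell_t$ of bounded $\omega_0$-plurisubharmonic
  functions with $\sup_M|\phi_t-\ell_t|=o(t)$. The limit
  \[ F_\infty(x)=\lim_{t\to\infty}\Lambda_{\omega_t}\alpha\,(x) \]
  exists at every $x\in M$, and each set $\{F_\infty\geq s\}$ is analytic. The
  function $F_\infty$ depends only on the classes $\Omega$ and $[\alpha]$.
\end{thm}

Suppose now that $\Omega=c_1(L)$ for an ample line bundle $L$.
Lejmi-Sz\'ekelyhidi~\cite{LSz15} attached an invariant $\mathcal{F}_\alpha(\X)$
to each test-configuration $\X$ for $(M,L)$, and proved that
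\begin{equation}\label{eq:LSz}
  \inf_{\omega\in\Omega}\Vert\Lambda_\omega\alpha-c\Vert_{L^2(\omega^n)}
  \geq\sup_{\X}\frac{-\mathcal{F}_\alpha(\X)}{\Vert\X\Vert}.
\end{equation}
We read the quotient as zero if $\Vert\X\Vert=0$. They made the following
conjecture, and checked it for the blowup of $\mathbf{P}^3$ at a point.

\begin{conj}\label{conj:LSz}
  Equality holds in \eqref{eq:LSz}.
\end{conj}

\begin{thm}\label{thm:tc}
  Conjecture~\ref{conj:LSz} is true for every polarized manifold. Both sides
  of \eqref{eq:LSz} equal $\big(\int(s-c)^2\,d\nu(s)\big)^{1/2}$.
\end{thm}

On toric manifolds we obtain a convergence theorem which, unlike that of
\cite{CS17}, has no numerical hypothesis. Let $P$ and $Q$ be the moment
polytopes of $\Omega$ and $[\alpha]$. For a compact convex set $K\subset P$,
let $|K|$ be its volume and let
\[ p(K)=\frac{d}{dr}\Big|_{r=0^+}|K+rQ| \]
be its perimeter with respect to $Q$.

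\begin{thm}\label{thm:toric}
  Suppose that $M$ is toric and that $\alpha,\omega_0$ are torus invariant. Use
  the moment map of $\omega_t$ to view $\Lambda_{\omega_t}\alpha$ as a function
  $f_t$ on $P$. Then $f_t$ converges uniformly on $P$ to a continuous convex
  function $f$, which is determined as follows. We have
  $\min f=\zeta=\inf_K p(K)/|K|$, and for each $s>\zeta$ the set $\{f\leq s\}$
  is the unique maximizer of
  \[ s|K|-p(K) \]
  among compact convex sets $K\subset P$. The maximum value is $\V(s)/n!$.
  Moreover $\max f$ is the largest slope of a toric subvariety, including $M$.
\end{thm}

This variational problem is familiar from the study of Cheeger sets and
calibrable convex bodies, see \cite{ACC05, CCMN08}. The function $f$ plays the
role of the optimal destabilizing convex function which
Sz\'ekelyhidi~\cite{Sz08} found for the Calabi functional.

The proofs apply to the inverse $\sigma_k$ flows considered in \cite{CS17}.
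Given constants $c_1,\ldots,c_n\geq0$, not all zero, put
\begin{equation}\label{eq:F}
  \Theta(\omega)=\sum_{k=1}^nc_k\binom nk\alpha^k\wedge\omega^{n-k},\qquad
  F(\omega)=\frac{\Theta(\omega)}{\omega^n}.
\end{equation}
For $c_1=1$ and $c_2=\ldots=c_n=0$ we have $F(\omega)=\Lambda_\omega\alpha$.

\begin{thm}\label{thm:general}
  Apart from the two formulas involving slopes of subvarieties,
  Theorems~\ref{thm:main}, \ref{thm:ray} and \ref{thm:toric} hold for the flow
  $\d_t\phi_t=-F(\omega_t)$. Here $\Lambda_\omega\alpha$ is replaced by
  $F(\omega)$, the number $n\,\pi^*[\alpha]\cdot\gamma^{n-1}$ by
  $\sum_kc_k\binom nk\pi^*[\alpha]^k\cdot\gamma^{n-k}$, and $p(K)$ by the sum
  of mixed volumes $\sum_kc_k\binom nkV(K[n-k],Q[k])$.
\end{thm}

We do not construct the bubbles predicted in \cite{DMS} as geometric limits,
nor do we prove any new smooth convergence of the metrics.

The paper is arranged as follows. Section~\ref{sec:convex} contains the
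monotonicity and convexity properties that we need. In Section~\ref{sec:C0} we
construct the ray $\ell_t$. In the $L^2$ metric this follows a known pattern for
gradient flows in nonpositive curvature, see Karlsson-Margulis~\cite{KM99},
Darvas-He~\cite{DH17} and especially Xia~\cite{Xia21}. We then use the
exponential $C^2$-estimate along the flow to improve the $L^2$ approximation to
a uniform one. In Section~\ref{sec:main} we prove Theorems~\ref{thm:main} and
\ref{thm:ray}. The first step is an inequality of Morse type,
$\V(s)\leq\int_M(s-F(\omega))_+\,\omega^n$, for each $s$ and each metric. The
second is to show that along the flow this becomes an equality in the limit
after integration over $s$, and hence for every $s$. Here we use the Legendre
transform of the ray as in Ross-Witt Nystr\"om~\cite{RWN14} and
Darvas-Xia~\cite{DX22}, together with Demailly's approximation
theorem~\cite{Dem92}. Theorems~\ref{thm:tc} and \ref{thm:toric} are proved in
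Sections~\ref{sec:tc} and \ref{sec:toric}.

\section{Convexity properties}\label{sec:convex}
We work with the general operator \eqref{eq:F} from the start, so that
Theorem~\ref{thm:general} is proved along with the others. Thus $\phi_t$ solves
$\d_t\phi_t=-F_t$ with $\phi_0=0$, where $F_t=F(\omega_t)$. The constant $c$ is
defined by $\int_M\Theta(\omega_0)=c\,\Omega^n$. A \emph{potential} is an
$\omega_0$-plurisubharmonic function $u\not\equiv-\infty$, and we write
$\omega_u=\omega_0+\ddc u$ and $\Theta_u=\Theta(\omega_u)$.

\begin{lemma}\label{lem:logconvex}
  On the positive $(1,1)$-forms at a point, $F$ is decreasing and $\log F$ is
  convex.
\end{lemma}
\begin{proof}
  Let $H$ be the matrix of $\omega$ in a unitary frame for $\alpha$. Then
  $F(\omega)=\sum_kc_k\sum_{|I|=k}\det\big((H^{-1})_I\big)$, where the
  subscript denotes a principal submatrix. The inverse of $(H^{-1})_I$ is a
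  Schur complement of $H$, so it is an increasing and concave matrix-valued
  function of $H$. Since $\log\det$ is increasing and concave, each term is
  decreasing and log-convex. Both properties are preserved by sums.
\end{proof}

Let $\mathcal{L}h=-DF_{\omega_t}(\ddc h)$ be the linearized operator, which is
elliptic. We have $\dot F_t=\mathcal{L}F_t$. Fix $a>0$ and an integer $b$ with
$a\leq F_0\leq b$. By the maximum principle,
\begin{equation}\label{eq:ab}
  a\leq F_t\leq b,\qquad -bt\leq\phi_t\leq-at.
\end{equation}
The flow exists for all time, and
\begin{equation}\label{eq:C2}
  \log\Lambda_\alpha\omega_t\leq C(t+1).
\end{equation}
This is proved in \cite[Section 3]{CS17}, extending \cite{Chen04}. In the arXiv
version of \cite{CS17} the estimate is printed without the logarithm. The proof
there applies the maximum principle to the logarithm of the largest eigenvalue,
and \eqref{eq:C2} is what it gives. By Green's formula, \eqref{eq:C2} implies
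that the Lipschitz constant of $\phi_t$ is at most $Ce^{Ct}$.

\begin{lemma}\label{lem:monotone}
  If $\Phi$ is convex, then $\int_M\Phi(F_t)\,\omega_t^n$ is nonincreasing in
  $t$.
\end{lemma}
\begin{proof}
  By approximation we can take $\Phi$ smooth. Let
  $\Theta'=\sum_{k<n}c_k\binom nk(n-k)\alpha^k\wedge\omega^{n-k-1}$, which is a
  closed form. Dropping the subscript $t$ and using $\Theta=F\omega^n$, we get
  \[ \begin{aligned}
    \frac{d}{dt}\int_M\Phi(F)\,\omega^n
    &=-\int_M\Phi'(F)\,\ddc F\wedge\Theta'
      -n\int_M\big(\Phi(F)-F\Phi'(F)\big)\,\ddc F\wedge\omega^{n-1}\\
    &=\int_M\Phi''(F)\,dF\wedge d^cF\wedge(\Theta'-nF\omega^{n-1})\\
    &=\int_M\Phi''(F)\,DF_\omega(dF\wedge d^cF)\,\omega^n.
  \end{aligned} \]
  This is nonpositive by Lemma~\ref{lem:logconvex}.
\end{proof}

For the $J$-flow the next lemma is due to Liu~\cite{Liu26}, in the sharper form
that $t^{1/2}F_t$ is nondecreasing. As in his work, it will let us pass from
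time averages to single times.

\begin{lemma}\label{lem:harnack}
  The function $tF_t(x)$ is nondecreasing in $t$ for every $x\in M$.
\end{lemma}
\begin{proof}
  Lemma~\ref{lem:logconvex} gives
  $\ddot F-\mathcal{L}\dot F=D^2F_\omega(\dot\omega,\dot\omega)\geq\dot F^2/F$.
  So $q=F+t\dot F$ satisfies
  \[ \dot q-\mathcal{L}q\geq\dot F+t\frac{\dot F^2}{F}=\frac{\dot F}{F}\,q. \]
  Since $q>0$ at $t=0$, the maximum principle gives $q\geq0$.
\end{proof}

It follows that for any $\lambda>1$,
\begin{equation}\label{eq:tauber}
  \frac{1}{t\log\lambda}\int_{t/\lambda}^tF_r\,dr\ \leq\ F_t\ \leq\
  \frac{1}{t\log\lambda}\int_t^{\lambda t}F_r\,dr.
\end{equation}

Let $d$ be the distance defined by the Mabuchi metric
$\int_M\dot u^2\,\omega_u^n$. We use the following facts.
\begin{enumerate}
\item[(G1)] Two bounded potentials are joined by a geodesic $\eta_t$, the
  upper envelope of the plurisubharmonic paths with these boundary values. It
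  is convex and Lipschitz in $t$. It depends monotonically on the endpoints,
  and is continuous along decreasing sequences of endpoints. If the endpoints
  $u,v$ are smooth K\"ahler potentials, then $\eta$ is $C^1$ up to the boundary
  and $d(u,v)^2=\int_M\dot\eta_0^2\,\omega_u^n$, for the parameter interval
  $[0,1]$. See \cite{Chen00, Dar17}.
\item[(G2)] The completion of the space of K\"ahler potentials is a CAT(0)
  space containing the bounded potentials, and its geodesics between bounded
  potentials are those in (G1). The distance is continuous along decreasing
  sequences, convergence in $d$ implies convergence in $L^1$, and
  $\int_M|u-v|\,\omega_u^n\leq Cd(u,v)$. See \cite{Dar17, Dar15}.
\item[(G3)] There is $K_0\geq0$, depending only on $(M,\omega_0)$, such that
  along a geodesic with smooth K\"ahler endpoints the quantity
  $\operatorname{ess\,sup}_M(\log\Lambda_{\omega_0}\omega_{\eta_t}-K_0\eta_t)$
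  is at most the affine interpolation of its values at the endpoints. This is
  the scalable Laplacian estimate of Darvas-Lu~\cite[Section 5]{DL20}.
\end{enumerate}

The flow is the negative gradient flow of the functional
\[ \J(u)=\sum_{k=1}^n\frac{c_k}{n-k+1}\binom nk\sum_{j=0}^{n-k}
   \int_Mu\,\alpha^k\wedge\omega_u^j\wedge\omega_0^{n-k-j}, \]
whose differential at $u$ is $\Theta_u$. It is defined on bounded potentials
and is continuous along decreasing sequences. Integration by parts shows that
it is concave along affine paths, so that
\begin{equation}\label{eq:concave}
  \int_M(v-u)\,\Theta_v\leq\J(v)-\J(u)\leq\int_M(v-u)\,\Theta_u.
\end{equation}
In particular $\J$ is increasing, and $\J(u+r)=\J(u)+rc\,\Omega^n$ for constant
$r$. We write $\Vert F(\omega)\Vert$ for the norm in $L^2(\omega^n)$.

\begin{lemma}\label{lem:Jconvex}
  The functional $\J$ is convex along geodesics. If $u$ is a smooth K\"ahler
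  potential and $v$ is a bounded potential, then
  \[ \J(v)\geq\J(u)-\Vert F(\omega_u)\Vert\,d(u,v). \]
\end{lemma}
\begin{proof}
  The first statement is standard, compare \cite{Chen04}. Viewing a geodesic
  $\eta$ as a function on the product of $M$ with a strip, $\ddc\J(\eta)$ is
  the fiber integral of a nonnegative combination of the positive currents
  $\alpha^k\wedge(\omega_0+\ddc\eta)^{n-k+1}$.

  For the second statement we can assume that $v$ is a smooth K\"ahler
  potential, by decreasing approximation. Let $\eta_t$, $t\in[0,1]$, join $u$
  to $v$. Convexity and \eqref{eq:concave} give
  \[ \J(v)-\J(u)\geq\int_M\frac{\eta_t-u}{t}\,\Theta_{\eta_t}. \]
  As $t\to0$ the integrand converges uniformly to $\dot\eta_0$, and
  $\Theta_{\eta_t}\to F(\omega_u)\omega_u^n$ weakly. Now apply the
  Cauchy-Schwarz inequality and (G1).
\end{proof}

\section{$C^0$-estimates}\label{sec:C0}
In this section we show that the flow stays uniformly within $o(t)$ of a
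geodesic ray. By Lemma~\ref{lem:monotone} the norms $\Vert F_t\Vert$ decrease
to a limit $B$, and $B>0$ by \eqref{eq:ab}. We have
\begin{equation}\label{eq:speed}
  \begin{gathered}
  \J(\phi_t)=-\int_0^t\Vert F_r\Vert^2\,dr=-B^2t+o(t),\\
  d(0,\phi_t)\leq\int_0^t\Vert F_r\Vert\,dr=Bt+o(t).
  \end{gathered}
\end{equation}
Applying Lemma~\ref{lem:Jconvex} with $u=\phi_T$ for large $T$, we find for each
$\epsilon>0$ a constant $C_\epsilon$ such that all bounded potentials satisfy
\begin{equation}\label{eq:Jlower}
  \J(v)\geq-(B+\epsilon)\,d(0,v)-C_\epsilon.
\end{equation}
Together with \eqref{eq:speed}, this shows that $d(0,\phi_t)=Bt+o(t)$.

\begin{lemma}\label{lem:L2close}
  Let $u_t,v_t$ be bounded potentials. Suppose that as $t\to\infty$ both
  families satisfy $d(0,\cdot)\leq Bt+o(t)$ and $\J\leq-B^2t+o(t)$. Then
  $d(u_t,v_t)=o(t)$.
\end{lemma}
\begin{proof}
  Let $w_t$ be the midpoint of the geodesic from $u_t$ to $v_t$. By convexity
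  $\J(w_t)\leq-B^2t+o(t)$, so \eqref{eq:Jlower} gives $d(0,w_t)\geq Bt-o(t)$.
  The CAT(0) inequality now gives
  \[ \tfrac14d(u_t,v_t)^2\leq\tfrac12d(0,u_t)^2+\tfrac12d(0,v_t)^2-d(0,w_t)^2
     \leq o(t^2). \qedhere \]
\end{proof}

The next lemma turns this into a uniform estimate. The point is that a ball of
radius $e^{-At}$ carries a fixed amount of the Monge-Amp\`ere mass of a
potential of size $O(t)$.

\begin{lemma}\label{lem:C0close}
  Let $u_t,v_t$ be potentials with $d(u_t,v_t)=o(t)$. Suppose that for some
  $A>0$ and all large $t$ we have $|u_t|,|v_t|\leq At$, and both functions have
  Lipschitz constant at most $e^{At}$. Then $\sup_M|u_t-v_t|=o(t)$.
\end{lemma}
\begin{proof}
  Fix a large $t$, write $u=u_t$, $v=v_t$, and put $r=e^{-At}$. Given $x\in M$,
  choose coordinates $z$ centered at $x$ and defined on the unit ball, with
  bounds independent of $x$. Let $0\leq\theta\leq1$ be a cutoff function
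  supported in $\{|z|<1/2\}$ and equal to $1$ on $\{|z|\leq1/4\}$. For a small
  $\kappa>0$, independent of $x$ and $t$, the function
  \[ G=\kappa\,\theta(z)\log(|z|^2+r^2) \]
  is a potential with $-At\leq G\leq0$. The measure $\omega_G^n$ has mass at
  least $(\kappa/2)^n$ on $\{|z|\leq r\}$, and the oscillation of $v-u$ on this
  ball is bounded by a uniform constant. So
  \begin{equation}\label{eq:ball}
    v(x)-u(x)\leq C+C\int_M(v-u)_+\,\omega_G^n.
  \end{equation}

  For $\delta\in(0,1)$ let $w=(1-\delta)v+\delta G$ and
  $U=\{u<w-4\delta At\}$. Since $|w-v|\leq2\delta At$, we have
  \[ \{v-u>6\delta At\}\subset U\subset\{v-u>2\delta At\}. \]
  By the comparison principle,
  \[ \delta^n\int_U\omega_G^n\leq\int_U\omega_w^n\leq\int_U\omega_u^n
     \leq\frac{1}{2\delta At}\int_M|u-v|\,\omega_u^n. \]
  Using $v-u\leq2At$ on $U$, together with (G2), we obtain
  \[ \int_M(v-u)_+\,\omega_G^n\leq6\delta At\,\Omega^n+C\delta^{-n-1}d(u,v). \]
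  With \eqref{eq:ball} this gives
  $\limsup_{t\to\infty}t^{-1}\sup_M(v_t-u_t)\leq C\delta$. Let $\delta\to0$,
  and then exchange the roles of $u_t$ and $v_t$.
\end{proof}

\begin{prop}\label{prop:ray}
  There is a geodesic ray $\ell_t$, with $-bt\leq\ell_t\leq-at$, such that
  \begin{enumerate}
  \item $\ell_t$ has Lipschitz constant at most $Ce^{At}$, for some $A,C>0$;
  \item $\sup_M|\phi_t-\ell_t|=o(t)$;
  \item the function $g=-\dot\ell_0$ satisfies $a\leq g\leq b$ and
    $\int_Mg^2\,\omega_0^n=B^2$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $\eta^T_t$, for $t\in[0,T]$, be the geodesic from $0$ to $\phi_T$. By
  \eqref{eq:ab} and (G1) we have $-bt\leq\eta^T_t\leq-at$. For $T'\geq T$,
  \[ d(0,\eta^{T'}_T)=\frac{T}{T'}\,d(0,\phi_{T'}),\qquad
     \J(\eta^{T'}_T)\leq\frac{T}{T'}\,\J(\phi_{T'}). \]
  So Lemma~\ref{lem:L2close} applies to $\phi_T$ and $\eta^{T'(T)}_T$, for any
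  choice of $T'(T)\geq T$. It follows that
  \[ e(T)=\sup_{T'\geq T}\frac{d(\phi_T,\eta^{T'}_T)}{T}\to0
     \qquad\text{as }T\to\infty. \]
  The distance between two geodesics in a CAT(0) space is convex, so
  $d(\eta^T_t,\eta^{T'}_t)\leq t\,e(T)$ for $t\leq T\leq T'$. Hence $\eta^T_t$
  converges as $T\to\infty$ to a potential $\ell_t$, with
  $-bt\leq\ell_t\leq-at$ and
  \[ d(\ell_t,\ell_{t'})=B|t-t'|,\qquad d(\phi_t,\ell_t)\leq t\,e(t). \]
  By (G2), $\ell_t$ is a geodesic ray in the sense of (G1).

  For $T\geq1$, the quantity in (G3) along $\eta^T$ is $\log n$ at $t=0$, and
  is at most $CT$ at $t=T$ by \eqref{eq:ab} and \eqref{eq:C2}. As
  $\eta^T_t\leq0$, we get $\Lambda_{\omega_0}\omega_{\eta^T_t}\leq ne^{Ct}$.
  This bound passes to $\ell_t$ and gives (1) by Green's formula. Then (2)
  follows from Lemma~\ref{lem:C0close}.

  For (3), take smooth K\"ahler potentials $v_j$ decreasing to $\ell_1$. The
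  geodesics $\eta^{(j)}_t$ from $0$ to $v_j$ decrease to $\ell_t$ on $[0,1]$.
  So the uniformly bounded functions
  $\dot\eta^{(j)}_0=\inf_{0<t\leq1}\eta^{(j)}_t/t$ decrease to $\dot\ell_0$,
  and $B^2=\lim_jd(0,v_j)^2=\int_Mg^2\,\omega_0^n$ by (G1).
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}
Products of currents will now be non-pluripolar products in the sense of
\cite{BEGZ10}. For a potential $\psi$ define
\[ m(\psi)=\int_M\omega_\psi^n,\qquad p(\psi)=\int_M\Theta_\psi, \]
and set $m=p=0$ for the function $-\infty$. For a residual class $\gamma$ write
$p(\gamma)=\sum_kc_k\binom nk\pi^*[\alpha]^k\cdot\gamma^{n-k}$, so that $\V(s)$
is the supremum of $0$ and the numbers $s\gamma^n-p(\gamma)$. We need the
following results, in which $\omega$ is any K\"ahler form in $\Omega$.
\begin{enumerate}
\item[(P1)] If $\psi\leq\psi'+C$, then $m(\psi)\leq m(\psi')$ and
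  $p(\psi)\leq p(\psi')$. See Witt Nystr\"om~\cite{WN19} and
  Darvas-Di Nezza-Lu~\cite{DDL18}.
\item[(P2)] Let $\psi$ be $\omega$-plurisubharmonic. There is an
  $\omega$-plurisubharmonic function $u\leq0$, the envelope of the singularity
  type of $\psi$, such that $(\omega+\ddc u)^n$ is carried by $\{u=0\}$, and
  $\alpha^k\wedge(\omega+\ddc u)^{n-k}$ has the same mass as
  $\alpha^k\wedge(\omega+\ddc\psi)^{n-k}$ for each $k$. See
  \cite[Sections 2 and 3]{DDL18}.
\item[(P3)] If $u\leq0$ is $\omega$-plurisubharmonic, then on $\{u=0\}$ the
  measures $\alpha^k\wedge(\omega+\ddc u)^{n-k}$ and
  $\alpha^k\wedge\omega^{n-k}$ agree. For $k=0$ this is due to Di
  Nezza-Trapani~\cite{DT21}. The other cases follow by applying it to
  $\omega+r\alpha$ and expanding in $r\geq0$.
\item[(P4)] Closed positive $(1,1)$-currents satisfy
  $\int_MT_1\wedge\ldots\wedge T_n\geq\prod_i\big(\int_MT_i^n\big)^{1/n}$. See
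  \cite{DDL21}.
\end{enumerate}

We say that $\chi$ has analytic singularities if locally
$\chi=\kappa\log\sum_i|h_i|^2+O(1)$, where $\kappa>0$ is rational and the $h_i$
generate a coherent ideal sheaf on $M$. If $\chi$ is a potential of this kind,
then on a log resolution $\pi^*\omega_\chi=S+[D]$, where $S$ is positive with
bounded local potentials. So $\gamma=[S]$ is a residual class with
$\gamma^n=m(\chi)$ and $p(\gamma)=p(\chi)$. In particular
\begin{equation}\label{eq:analytic}
  s\,m(\chi)-p(\chi)\leq\V(s).
\end{equation}

We start with the inequality of Morse type.

\begin{prop}\label{prop:morse}
  For a K\"ahler form $\omega\in\Omega$ let
  $W_\omega(s)=\int_M(s-F(\omega))_+\,\omega^n$. Then
  \[ s\,m(\psi)-p(\psi)\leq W_\omega(s) \]
  for every potential $\psi$, and $\V(s)\leq W_\omega(s)$.
\end{prop}
\begin{proof}
  The masses depend only on the current $\omega_\psi$, so we can use $\omega$
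  as the reference form. Let $u$ be as in (P2). By (P3),
  \[ m(\psi)=\int_{\{u=0\}}\omega^n,\qquad
     p(\psi)\geq\int_{\{u=0\}}F(\omega)\,\omega^n, \]
  and the first inequality follows.

  Let $\gamma=\pi^*\Omega-[D]$ be residual. For $\epsilon\in(0,1)$ the class
  $\gamma_\epsilon=\pi^*\Omega-(1-\epsilon)[D]$ is nef and big. If
  $S\in\gamma_\epsilon$ is a positive current with minimal singularities, then
  its non-pluripolar powers represent the powers of $\gamma_\epsilon$, by
  \cite[Section 1]{BEGZ10}. The current $\pi_*(S+(1-\epsilon)[D])$ is
  $\omega_\psi$ for a potential $\psi$, and it agrees with $S$ on a Zariski
  open set. So $m(\psi)=\gamma_\epsilon^n$ and $p(\psi)=p(\gamma_\epsilon)$.
  Apply the first inequality and let $\epsilon\to0$.
\end{proof}

For the converse we use the Legendre transform of the ray in
Proposition~\ref{prop:ray},
\[ \psi_s=\inf_{t\geq0}\,(\ell_t+st). \]
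By Kiselman's minimum principle, $\psi_s$ is either a potential or identically
$-\infty$. It is increasing and concave in $s$, with $\psi_s\leq0$, and
$\psi_s=0$ for $s\geq b$. Since $\ell_t(x)$ is convex in $t$ with slopes in
$[-b,-a]$, we have
\begin{equation}\label{eq:legendre}
  \ell_t=\sup_{0\leq s\leq b}(\psi_s-st),\qquad\{\psi_s=0\}=\{g\leq s\}.
\end{equation}
Write $m(s)=m(\psi_s)$ and $p(s)=p(\psi_s)$. These are nondecreasing by (P1).

The $\psi_s$ need not have analytic singularities, and for a general potential
an approximation can change the masses by a definite amount. The Lipschitz
bound on $\ell_t$ lets us approximate while staying almost below the ray.

\begin{lemma}\label{lem:demailly}
  Suppose that $s\in[0,b]$ and $\psi_s\not\equiv-\infty$, and let $\epsilon>0$.
  There is a potential $\chi\leq0$ with analytic singularities such that
  $\omega_\chi$ is a K\"ahler current, and for some constant $C$ and all
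  $t\geq0$,
  \[ \psi_s-C\leq\chi\leq\ell_t+(s+\epsilon)t+C. \]
\end{lemma}
\begin{proof}
  By Demailly~\cite[Proposition 3.7]{Dem92} there are functions $u_k$ with
  analytic singularities, and numbers $\epsilon_k\to0$, such that
  $\omega_0+\ddc u_k\geq-\epsilon_k\omega_0$ and
  \[ \psi_s(x)\leq u_k(x)\leq\sup_{B(x,r)}\psi_s
     +C_0\Big(\frac{|\log r|}{k}+1\Big) \]
  for all $x$ and all $r\leq r_0$. Here $C_0$ does not depend on $k$. Take
  $r=r_0e^{-At}$. Using $\psi_s\leq\ell_t+st$ and
  Proposition~\ref{prop:ray}(1), we get
  \[ u_k-st\leq\ell_t+\frac{C_0A}{k}\,t+C. \]
  Subtract a constant so that $u_k\leq0$, and let $\chi=(1-\beta)u_k$ for a
  rational $\beta\in(\epsilon_k,1)$. Then
  $\omega_\chi\geq(\beta-\epsilon_k)\omega_0$ and $\chi\geq u_k\geq\psi_s-C$.
  Since $\ell_t\geq-bt$, we also have
  \[ \chi-st\leq(1-\beta)(u_k-st)
     \leq\ell_t+\Big(\beta b+\frac{C_0A}{k}\Big)t+C. \]
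  It remains to take $k$ large and $\beta$ small.
\end{proof}

Given an integer $N\geq1$ and $\epsilon>0$, let $\delta=b/N$ and $s_j=j\delta$.
Let $I$ be the set of $0\leq j<N$ with $\psi_{s_j}\not\equiv-\infty$. It is of
the form $\{j_0,\ldots,N-1\}$, possibly empty. For $j\in I$ let $\chi_j$ be
given by Lemma~\ref{lem:demailly} with $s=s_j$, and put $\chi_N=0$. Define
\begin{equation}\label{eq:vt}
  v_t=\max_{j\in I\cup\{N\}}(\chi_j-s_jt).
\end{equation}
By the lemma and \eqref{eq:legendre}, for a constant $C$ independent of $t$,
\begin{equation}\label{eq:vtclose}
  \ell_t-\delta t-C\leq v_t\leq\ell_t+\epsilon t+C.
\end{equation}

\begin{lemma}\label{lem:slope}
  We have $\displaystyle\ \delta\sum_{j\in I}p(\chi_j)\leq
  (b+\epsilon)c\,\Omega^n-B^2$.
\end{lemma}
\begin{proof}
  Let $w_N=-bt$, and $w_j=\max\{\chi_j-s_jt,\,w_{j+1}\}$ for $j\in I$. These are
  bounded potentials, the last of which is $v_t$, and
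  $w_{j+1}\leq-s_{j+1}t$. On the plurifine open set $\{\chi_j-s_jt>w_{j+1}\}$
  we have $\Theta_{w_j}=\Theta_{\chi_j}$. So by \eqref{eq:concave},
  \[ \J(w_j)-\J(w_{j+1})\geq\int_M(\chi_j-s_jt-w_{j+1})_+\,\Theta_{\chi_j}
     \geq\int_M(\chi_j+\delta t)_+\,\Theta_{\chi_j}. \]
  The measure $\Theta_{\chi_j}$ does not charge $\{\chi_j=-\infty\}$, so the
  right side is $\delta p(\chi_j)t+o(t)$. Summing over $j$ gives
  \[ \J(v_t)\geq-bc\,\Omega^nt+\delta t\sum_{j\in I}p(\chi_j)-o(t). \]
  On the other hand $v_t\leq\phi_t+\epsilon t+o(t)$, by \eqref{eq:vtclose} and
  Proposition~\ref{prop:ray}(2). By \eqref{eq:speed} this gives
  $\J(v_t)\leq-B^2t+\epsilon c\,\Omega^nt+o(t)$, and the lemma follows.
\end{proof}

By Lemma~\ref{lem:monotone} the functions $W_{\omega_t}$ decrease to a convex
function $W$. The key step is the following.

\begin{prop}\label{prop:key}
  We have $W=\V$ and $g_*(\omega_0^n)=\nu$. For almost every $s\in[0,b]$,
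  \begin{equation}\label{eq:optimal}
    m(s)=\nu((-\infty,s]),\qquad s\,m(s)-p(s)=\V(s).
  \end{equation}
\end{prop}
\begin{proof}
  By (P1) we have $m(\chi_j)\geq m(s_j)$ and $p(\chi_j)\geq p(s_j)$ for
  $j\in I$. For the other indices $j<N$ we have $m(s_j)=p(s_j)=0$ and
  $\V(s_j)\geq0$. So Lemma~\ref{lem:slope} and \eqref{eq:analytic} give
  \[ \begin{aligned}
    \delta\sum_{j<N}p(s_j)&\leq(b+\epsilon)c\,\Omega^n-B^2,\\
    \delta\sum_{j<N}\V(s_j)&\geq\delta\sum_{j<N}s_jm(s_j)
      -(b+\epsilon)c\,\Omega^n+B^2.
  \end{aligned} \]
  These are Riemann sums of monotone functions. Letting $\epsilon\to0$ and
  $N\to\infty$, we find that both $\int_0^b\V\,ds$ and
  $\int_0^b(s\,m(s)-p(s))\,ds$ are at least
  \[ R=\int_0^bs\,m(s)\,ds-bc\,\Omega^n+B^2. \]

  Let $\mu(s)=\int_{\{g\leq s\}}\omega_0^n$. By \eqref{eq:legendre} and (P3) we
  have $m(s)\geq\mu(s)$, and by Proposition~\ref{prop:ray}(3),
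  \[ \int_0^bs\,\mu(s)\,ds=\frac12\int_M(b^2-g^2)\,\omega_0^n
     =\frac12b^2\Omega^n-\frac12B^2. \]
  It follows that
  \[ R\geq\frac12b^2\Omega^n-bc\,\Omega^n+\frac12B^2
     =\lim_{t\to\infty}\frac12\int_M(b-F_t)^2\,\omega_t^n
     =\int_0^bW\,ds. \]
  But $\V(s)\leq W(s)$ and $s\,m(s)-p(s)\leq W(s)$ for every $s$, by
  Proposition~\ref{prop:morse}. So all of these inequalities between integrals
  are equalities. Therefore $\V=W$ on $[0,b]$ by continuity, and for almost
  every $s\in[0,b]$ we have $m(s)=\mu(s)$ and $s\,m(s)-p(s)=\V(s)$. For
  $s\leq0$ we have $W=0=\V$. For $s\geq b$ we have
  $W(s)=(s-c)\Omega^n\leq\V(s)$, by taking $\gamma=\Omega$. So $W=\V$ on $\R$.

  By Proposition~\ref{prop:morse}, the affine function
  $s'\mapsto s'm(s)-p(s)$ lies below $W=\V$. For almost every $s\in[0,b]$ it
  touches $\V$ at $s'=s$, and then $m(s)=\V'(s)=\nu((-\infty,s])$ wherever $\V$
  is differentiable. Thus $\mu(s)=\nu((-\infty,s])$ almost everywhere on
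  $[0,b]$. Both functions are right continuous, vanish for $s<a$, and equal
  $\Omega^n$ for $s\geq b$. So they agree everywhere, which says that
  $g_*(\omega_0^n)=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The measure $\nu_t=(F_t)_*(\omega_t^n)$ is supported in $[a,b]$, and is the
  second derivative of $W_{\omega_t}$. Since $W_{\omega_t}$ decreases to $\V$,
  we get $\nu_t\to\nu$ weakly. For convex $\Phi$, Lemma~\ref{lem:monotone}
  shows that $\int\Phi\,d\nu_t$ decreases to $\int\Phi\,d\nu$. The initial
  metric is arbitrary and $\nu$ does not depend on it, so this limit is the
  infimum over all metrics. This proves (1).

  We prove (3) next. As $\V(s)=\int(s-s')_+\,d\nu(s')$, the smallest point in
  the support of $\nu$ is $\inf\{s:\V(s)>0\}$. By the definition of $\V$ this
  is $\zeta$. Let $\xi$ be the largest point in the support. For $s>\zeta$ the
  set $\{\psi_s=0\}=\{g\leq s\}$ is nonempty, so $\psi_s$ is a potential. By
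  (P4) and multilinearity, $m(\psi)^{1/n}$ is concave along affine paths of
  potentials. Together with (P1) and the concavity of $\psi_s$ in $s$, this
  shows that $m(s)^{1/n}$ is concave on $(\zeta,\infty)$. In particular $m$ is
  continuous there. Since $p$ is monotone, and $\psi_s=0$ for $s\geq b$, we
  conclude that
  \begin{equation}\label{eq:alls}
    \text{both identities in \eqref{eq:optimal} hold for every }s>\zeta.
  \end{equation}
  So $\nu([\zeta,s])^{1/n}$ is concave on $(\zeta,\infty)$, and on
  $[\zeta,\infty)$ by right continuity. A nondecreasing concave function is
  strictly increasing until it becomes constant, so the support of $\nu$ is
  $[\zeta,\xi]$. For $s>\zeta$ we have $\V(s)>0$, so by (P4), for any $k$ with
  $c_k>0$,
  \[ s\,m(s)>p(s)\geq c_k\binom nk\big([\alpha]^n\big)^{k/n}m(s)^{1-k/n}. \]
  Letting $s$ decrease to $\zeta$ gives
  $\nu(\{\zeta\})\geq\big(c_k\binom nk/\zeta\big)^{n/k}[\alpha]^n>0$.

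  For (2), we first show that for every $x$ the slopes of the convex function
  $t\mapsto\ell_t(x)$ lie in $[-\xi,-\zeta]$. We have $g\leq\xi$ almost
  everywhere, so the potential $\psi_\xi$ vanishes almost everywhere, and hence
  everywhere. This gives the lower bound. Suppose that
  $\psi_s\not\equiv-\infty$ for some $s<\zeta$. Each $s'\in(s,\zeta)$ can be
  written as $\lambda s+(1-\lambda)b$ with $0<\lambda<1$. Then
  $\psi_{s'}\geq\lambda\psi_s$, so $m(s')\geq(1-\lambda)^n\Omega^n>0$, which
  contradicts \eqref{eq:optimal}. Thus for $s<\zeta$ the convex function
  $\ell_t(x)+st$ is unbounded below, and so it is nonincreasing. This gives the
  upper bound.

  Now \eqref{eq:tauber} and Proposition~\ref{prop:ray}(2) show that for fixed
  $\lambda>1$, uniformly on $M$,
  \begin{equation}\label{eq:squeeze}
    \frac{\ell_{t/\lambda}-\ell_t}{t\log\lambda}-o(1)\leq F_t\leq
    \frac{\ell_t-\ell_{\lambda t}}{t\log\lambda}+o(1).
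  \end{equation}
  Therefore
  \[ \zeta\,\frac{1-\lambda^{-1}}{\log\lambda}-o(1)\leq F_t\leq
     \xi\,\frac{\lambda-1}{\log\lambda}+o(1). \]
  Letting $\lambda\to1$ gives $\liminf_t\min F_t\geq\zeta$ and
  $\limsup_t\max F_t\leq\xi$. Since $\nu_t\to\nu$, and $\zeta,\xi$ lie in the
  support of $\nu$, it follows that $\min F_t\to\zeta$ and $\max F_t\to\xi$.

  It remains to identify $\xi$ for the $J$-flow. On the regular part of a
  subvariety $Z$ of dimension $q$ we have
  $q\,\alpha\wedge\omega_t^{q-1}\leq F_t\,\omega_t^q$. So $c(Z)\leq\max F_t$,
  and in the limit $c(Z)\leq\xi$. Conversely let $s>\sup_Zc(Z)$. Then there is
  $\epsilon>0$ such that
  \[ \int_Zs\,\omega_0^q-q\,\alpha\wedge\omega_0^{q-1}\geq
     \epsilon\int_Z\omega_0^q \]
  for all $Z$, including $M$. Under this hypothesis, the twisted form of the
  theorem of G.~Chen~\cite{GChen21} gives a metric $\omega\in\Omega$ with
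  $\Lambda_\omega\alpha+\tau\alpha^n/\omega^n=s$, for a constant $\tau>0$.
  Running the flow from this metric shows that $\xi\leq s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
  The ray is given by Proposition~\ref{prop:ray}. By convexity, $\ell_t(x)/t$
  increases to a limit, which we call $-F_\infty(x)$. Letting $t\to\infty$ and
  then $\lambda\to1$ in \eqref{eq:squeeze}, we get $F_t(x)\to F_\infty(x)$.

  Suppose that $F_\infty(x)\geq s$, so that $\ell_t(x)\leq-st$ for all $t$. For
  $s'<s$, Proposition~\ref{prop:ray}(1) gives
  \[ \psi_{s'}\leq\ell_t+s't\leq-(s-s')t+C\qquad\text{on }B(x,e^{-At}). \]
  So the Lelong number of $\psi_{s'}$ at $x$ is at least $(s-s')/A$. Here we
  normalize $\log|z|$ to have Lelong number $1$, and give the function
  $-\infty$ infinite Lelong numbers. Conversely, if this holds for all $s'<s$,
  then $\psi_{s'}(x)=-\infty$ for all $s'<s$, and so $F_\infty(x)\geq s$. By
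  Siu's theorem $\{F_\infty\geq s\}$ is an intersection of analytic sets, and
  so it is analytic.

  Finally let $\alpha'=\alpha+\ddc h$ be another K\"ahler form, with functional
  $\J'$. Let $\phi'_t$ solve the flow for $\alpha'$, starting from any smooth
  K\"ahler potential. Write $\alpha'^k-\alpha^k=\ddc h\wedge\beta_k$ with
  $\beta_k$ smooth and closed. Integration by parts gives
  \[ \J'(u)-\J(u)=\sum_k\frac{c_k}{n-k+1}\binom nk\int_Mh\,\beta_k\wedge
     \big(\omega_u^{n-k+1}-\omega_0^{n-k+1}\big), \]
  which is bounded independently of $u$, as observed in \cite{CS17}. By
  Theorem~\ref{thm:main} both flows have the same constant
  $B^2=\int s^2\,d\nu$. So \eqref{eq:speed} also holds for $\phi'_t$, and
  Lemmas~\ref{lem:L2close} and \ref{lem:C0close} give
  $\sup_M|\phi_t-\phi'_t|=o(t)$. Since $F_\infty=-\lim\phi_t/t$, the two flows
  have the same function $F_\infty$.
\end{proof}

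\begin{remark}
  Let us verify \eqref{eq:surface}. For $n=2$ and $s>0$ we have
  \[ s\gamma^2-2\,\pi^*[\alpha]\cdot\gamma
     =\frac1s\Big((s\gamma-\pi^*[\alpha])^2-[\alpha]^2\Big). \]
  If this is positive, then $s\gamma-\pi^*[\alpha]$ has positive square and
  meets the nef class $\gamma$ positively, so it is big. By the Zariski
  decomposition~\cite{Bou04} its square is at most its volume, which is at most
  $\vol(s\Omega-[\alpha])$. Conversely, if $s\Omega-[\alpha]$ is big with
  negative part $D$, then $\gamma=\Omega-s^{-1}[D]$ is a K\"ahler class with
  $(s\gamma-[\alpha])^2=\vol(s\Omega-[\alpha])$.
\end{remark}

\section{Test-configurations}\label{sec:tc}
In this section $F(\omega)=\Lambda_\omega\alpha$, and $\omega_0$ is the
curvature of a Hermitian metric on $L$. As in \cite{LSz15}, a
test-configuration $\X$ is given by a basis $e_i$ of $H^0(M,L^r)$, with $L^r$
very ample, together with integer weights $\lambda_i$. It defines the Bergman
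ray
\[ v^{\X}_t=\frac1r\log\sum_ie^{\lambda_it}|e_i|^2. \]
There is a geodesic ray $\ell^{\X}_t$ starting at $0$ such that
$\ell^{\X}_t-v^{\X}_t$ is bounded on $M\times[0,\infty)$, see
\cite{PS07, Ber16}. Let $\mathcal{E}$ be the functional with differential
$\omega_u^n$ and $\mathcal{E}(0)=0$. The invariants in \eqref{eq:LSz} are
\[ \mathcal{F}_\alpha(\X)=\lim_{t\to\infty}
   \frac{(\J-c\,\mathcal{E})(v^{\X}_t)}{t},\qquad
   \Vert\X\Vert^2=\min_{\tau\in\R}\int_M(\dot\ell^{\X}_0-\tau)^2\,\omega_0^n. \]
The first formula is how $\mathcal{F}_\alpha$ arises in
\cite[Section 2]{LSz15}, and the second is a theorem of Hisamoto~\cite{His16}.
We use the volume form $\omega^n$ in place of $\omega^n/n!$, which multiplies
the two sides of \eqref{eq:LSz} by the same factor.

\begin{proof}[Proof of Theorem~\ref{thm:tc}]
  Let $B_0^2=\int(s-c)^2\,d\nu=B^2-c^2\Omega^n$. By Theorem~\ref{thm:main} the
  left side of \eqref{eq:LSz} is $B_0$. We can assume that $B_0>0$, since
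  otherwise the trivial test-configuration gives equality.

  We first show that the path $v_t$ in \eqref{eq:vt} is a Bergman ray, up to a
  bounded error. Suppose that $\chi_j$ has the singularities of the ideal
  $\mathfrak{a}$ with coefficient $\kappa$. Let $\pi$ be the blowup of
  $\mathfrak{a}$, with exceptional divisor $E$. As $\omega_{\chi_j}$ is a
  K\"ahler current, $\pi^*L-\kappa'E$ is nef for some $\kappa'>\kappa$. Also
  $\pi^*L-\kappa''E$ is ample for small $\kappa''>0$, and so $\pi^*L-\kappa E$
  is ample. For sufficiently divisible $r$, the bundle $r(\pi^*L-\kappa E)$ is
  therefore generated by a space of sections $H_j\subset H^0(M,L^r)$. A basis
  $e_{j,i}$ of $H_j$ satisfies
  \[ \frac1r\log\sum_i|e_{j,i}|^2=\chi_j+O(1). \]
  Choose one $r$ which works for all $j\in I$, such that $L^r$ is very ample
  and the $rs_j$ are integers, and put $H_N=H^0(M,L^r)$. Take a basis adapted
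  to the flag of subspaces $\sum_{i\leq j}H_i$, and give weight $-rs_j$ to the
  elements added at step $j$. The resulting test-configuration $\X$ has
  $v^{\X}_t=v_t+O(1)$ for $t\geq0$.

  Take $N$ so large that $\delta\leq\epsilon$. By \eqref{eq:vtclose} we have
  $|\ell^{\X}_t-\ell_t|\leq\epsilon t+C$. Comparing the two geodesics on
  $[0,T]$ using (G1), and letting $T\to\infty$, we get
  $|\ell^{\X}_t-\ell_t|\leq\epsilon t$. Hence
  $|\dot\ell^{\X}_0+g|\leq\epsilon$. As $g_*(\omega_0^n)=\nu$ has barycenter
  $c$, it follows that $\Vert\X\Vert=B_0+O(\epsilon)$.

  Along the flow,
  \[ (\J-c\,\mathcal{E})(\phi_t)=-\int_0^t\big(\Vert F_r\Vert^2
     -c^2\Omega^n\big)\,dr=-B_0^2t+o(t). \]
  Both $\J$ and $\mathcal{E}$ are Lipschitz for the uniform norm, and
  $|v^{\X}_t-\phi_t|\leq\epsilon t+o(t)$. So
  $\mathcal{F}_\alpha(\X)=-B_0^2+O(\epsilon)$. Thus
  $-\mathcal{F}_\alpha(\X)/\Vert\X\Vert\to B_0$ as $\epsilon\to0$, which
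  together with \eqref{eq:LSz} completes the proof.
\end{proof}

\section{Toric manifolds}\label{sec:toric}
We return to the general operator $F$, and assume that $M$ is toric with
$\alpha,\omega_0$ torus invariant. Then $\phi_t$, $\ell_t$ and $\psi_s$ are
invariant too. On the dense orbit we use the variables $x_i=\log|z_i|^2$, and
write $\omega_0=\ddc\rho_0$, where $\rho_0:\R^n\to\R$ is convex and
$\nabla\rho_0(\R^n)$ is the interior of $P$. Let $\rho_t=\rho_0+\phi_t$, and
let $u_t$ be its Legendre transform, which is continuous and convex on $P$.
The moment map $\nabla\rho_t$ pushes $\omega_t^n$ forward to $n!\,dy$. The
function $f_t$ is continuous on $P$, and in the interior
\[ f_t(y)=F_t(\nabla u_t(y))=\d_tu_t(y). \]

For an invariant potential $\psi$, let $K(\psi)\subset P$ be the closure of the
set of subgradients of the convex function $\rho_0+\psi$. It is a compact
convex set, and
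\begin{equation}\label{eq:toricmass}
  m(\psi)=n!\,|K(\psi)|,\qquad p(\psi)=n!\,p(K(\psi)).
\end{equation}
The first formula is in \cite{BB13}. The second follows by applying it to
$\omega_\psi+r\alpha$, whose convex set is $K(\psi)+rQ$, and expanding in $r$.

\begin{lemma}\label{lem:perimeter}
  For every compact convex $K\subset P$ and every $t$ we have
  $\int_Kf_t\,dy\leq p(K)$.
\end{lemma}
\begin{proof}
  Define $\psi$ by
  $(\rho_0+\psi)(x)=\sup_{y\in K}\big(\langle x,y\rangle-u_t(y)\big)$. Then
  $\psi\leq\phi_t$, so $\psi$ extends to an invariant potential on $M$, and
  $K(\psi)=K$. We have $\psi=\phi_t$ wherever $\nabla\rho_t\in K$. By (P3),
  applied to $\omega_t$ and $\psi-\phi_t$, the measure $\Theta_\psi$ equals
  $F_t\,\omega_t^n$ on this set. Now use \eqref{eq:toricmass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
  The Legendre transform is an isometry for the uniform norm. By
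  Guan~\cite{Guan99} it turns geodesics between smooth invariant potentials
  into affine paths, and by uniform approximation the same holds for continuous
  invariant potentials. So the Legendre transform of $\rho_0+\ell_t$ is
  $u_0+tf$ for some function $f$ on $P$. Proposition~\ref{prop:ray}(2) now says
  that
  \begin{equation}\label{eq:ut}
    \sup_P|u_t-u_0-tf|=o(t).
  \end{equation}
  Thus $f$ is the uniform limit of $u_t/t$, so it is continuous and convex.

  In the interior of $P$ we have
  $\d_t\nabla u_t=\nabla f_t=(D^2u_t)\nabla F_t$. Therefore
  \[ \d_tf_t=\dot F_t+\langle\nabla F_t,(D^2u_t)\nabla F_t\rangle\geq\dot F_t, \]
  where the derivatives of $F_t$ are evaluated at $\nabla u_t(y)$. By
  Lemma~\ref{lem:harnack}, $tf_t(y)$ is nondecreasing in $t$, and by continuity
  this holds on all of $P$. So \eqref{eq:tauber} holds with $f_t$ in place of
  $F_t$. Combining this with \eqref{eq:ut}, we get uniformly on $P$
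  \[ \frac{1-\lambda^{-1}}{\log\lambda}\,f-o(1)\leq f_t\leq
     \frac{\lambda-1}{\log\lambda}\,f+o(1). \]
  Letting $\lambda\to1$ shows that $f_t\to f$ uniformly.

  By Theorem~\ref{thm:main} we now have $\nu=n!\,f_*(dy)$, so $\min f=\zeta$
  and $\max f=\xi$. Letting $t\to\infty$ in Lemma~\ref{lem:perimeter}, we find
  that every compact convex $K\subset P$ satisfies
  \begin{equation}\label{eq:cheeger}
    s|K|-p(K)\leq\int_K(s-f)\,dy\leq\int_P(s-f)_+\,dy=\frac{\V(s)}{n!}.
  \end{equation}
  Let $s>\zeta$. By \eqref{eq:alls} and \eqref{eq:toricmass}, equality holds
  for $K=K(\psi_s)$. Conversely, equality forces $K$ to agree with
  $\{f\leq s\}$ up to a null set, since the level set $\{f=s\}$ of the convex
  function $f$ is null for $s>\min f$. Both sets are compact and convex with
  positive volume, so they are equal. The maximum in \eqref{eq:cheeger} is thus
  positive for $s>\zeta$, while the left side is nonpositive for $s=\zeta$.
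  This gives $\zeta=\inf_Kp(K)/|K|$.

  Finally, for the $J$-flow we have seen that $c(Z)\leq\xi$ for every $Z$. If
  $s$ exceeds the slopes of all toric subvarieties, including $M$, then
  \cite[Theorem 3]{CS17} gives a metric $\omega\in\Omega$ with
  $\Lambda_\omega\alpha\leq s$. Running the flow from this metric shows that
  $\xi\leq s$. So $\max f$ is the largest of these slopes.
\end{proof}

\end{document}
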